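# Besicovitch's rectifiability theorem for arbitrary norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a measure on a finite-dimensional normed space with positive and finite $1$-dimensional density almost everywhere is $1$-rectifiable. It suffices that the upper and lower densities agree up to a factor depending only on the dimension. The main step is the classification of $1$-uniform measures: they are exactly the length measures of geodesic lines. These statements fail in $\ell^1$.

**Keywords:** rectifiability, density, uniform measure, norm, geodesic, weak constant density.

**MSC (2020):** 28A75 (primary); 28A78, 46B20 (secondary).

## 1. Introduction

Besicovitch [5] proved that a planar set of finite length is rectifiable if its density exists almost everywhere. Morse and Randolph [20] extended this to general measures in the plane, and Moore [19] to Euclidean $\mathbb R^n$. For a Radon measure $\mu$, set
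$$
\Theta_*(\mu,x):=\liminf_{r\to0}\frac{\mu(B(x,r))}{2r},\qquad \Theta^*(\mu,x):=\limsup_{r\to0}\frac{\mu(B(x,r))}{2r}.
$$
Moore's theorem states that $\mu$ is $1$-rectifiable if $0<\Theta^*<1.01\,\Theta_*<\infty$ almost everywhere. Here *$1$-rectifiable* means that $\mu\ll\mathcal H^1$ and that $\mu$ is concentrated on countably many Lipschitz curves. Preiss [21] obtained the analogous theorem for densities of every dimension. Its extension to the balls of other norms is a long-standing problem, see [8, Chapter 10] and [17].

For one-dimensional *Hausdorff measure* there is a purely metric result. Preiss and Tišer [22] proved that, in any metric space, a set $E$ of finite length is rectifiable if $\mathcal H^1\llcorner E$ has lower density greater than $(2+\sqrt{46})/12$ almost everywhere; see [9] for an improved constant. This does not settle the one-dimensional problem, because the density may exist and lie below the threshold. Indeed, we give a counterexample in $\ell^1$ in Section 1.3, so no argument valid in all metric spaces can settle it.

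The other related results restrict the shape of the ball. Wilson [25] treats sets of unit Hausdorff density for strictly convex norms, and Julia and Merlo [14] treat such sets for suitable distances on homogeneous groups. Lorent [17] studies locally $2$-uniform measures in $\ell_\infty^3$. Antonelli and Merlo [2], using [6], prove the one-dimensional theorem for the Korányi distance on the first Heisenberg group.

We prove the one-dimensional theorem for every norm.

**Theorem 1.1.** *For every $n$ there is $\varepsilon_n>0$ with the following property. Let $\|\cdot\|$ be any norm on $\mathbb R^n$, and let $\mu$ be a Radon measure whose densities with respect to $\|\cdot\|$ satisfy*
$$
0<\Theta^*(\mu,x)\le(1+\varepsilon_n)\,\Theta_*(\mu,x)<\infty\qquad\text{for $\mu$-almost every }x.
$$
*Then $\mu$ is $1$-rectifiable.*

Conversely, rectifiable measures have a density by a theorem of Kirchheim [15]. Thus the existence of a positive and finite density characterizes $1$-rectifiability for every norm.

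We call a non-zero Radon measure $\nu$ *uniform* if $\nu(B(x,r))=2r$ for all $x\in\operatorname{supp}\nu$ and all $r>0$. We call it *geodesic* if $\nu=\gamma_\#\mathcal L^1$ for an isometric embedding $\gamma:\mathbb R\to(\mathbb R^n,\|\cdot\|)$. Theorem 1.1 follows from a complete classification.

**Theorem 1.2.** *A measure on a finite-dimensional normed space is uniform if and only if it is geodesic.*

The classification also has a quantitative consequence. For the Euclidean norm, the weak constant density condition implies uniform rectifiability. This is due to David and Semmes [7] for sets of dimension one or two or of codimension one, and to Tolsa [24] in general. We obtain the one-dimensional statement for every norm.

**Theorem 1.3.** *Let $E$ be a closed subset of $(\mathbb R^n,\|\cdot\|)$ with $C_0^{-1}r\le\mathcal H^1(E\cap B(x,r))\le C_0r$ for $x\in E$ and $0<r<\operatorname{diam}E$. Call $(x,R)\in E\times(0,\operatorname{diam}E)$ good if some Radon measure $\sigma$ with support $E$ satisfies*
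$$
|\sigma(B(w,t))-2t|\le\varepsilon_nR\qquad\text{for all }w\in E\cap B(x,R),\ 0<t\le R.
$$
*Suppose that the remaining pairs lie in a Borel set $\mathcal B$ such that*
$$
\int_0^R\int_{E\cap B(x,R)}\mathbf 1_{\mathcal B}(y,t)\,d\mathcal H^1(y)\,\frac{dt}t\le C_1R\qquad\text{for all }x\in E,\ R>0.
$$
*Then for all $x\in E$ and $R>0$ the set $E\cap B(x,R)$ lies on a curve of length at most $C(n,C_0,C_1)R$. In particular, $E$ is uniformly rectifiable.*

### 1.1 The Euclidean strategy

Tangent measures of a measure with density are multiples of uniform measures. In Euclidean space one expands the Gaussian integrals of a uniform measure and obtains polynomial equations for its support. In dimension one these lead to the conclusion that the support is a straight line. The Marstrand–Mattila criterion then gives rectifiability, see [8, 21].

For a general norm there are no such equations, and uniform measures need not be flat. For example, in $\ell_\infty^2$ the graph of every $1$-Lipschitz function supports one.

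### 1.2 The strategy for a general norm

Let $\nu$ be uniform, with support $S$. The proof of Theorem 1.2 has two ingredients.

*Reflection.* The distance from a point $x\in S$ pushes $\nu$ forward to twice Lebesgue measure on $[0,\infty)$. An arc of $S$ moving away from $x$ accounts for at least one copy of Lebesgue measure. At most one copy is left for the other points at the same distances, and this forces them to form a geodesic arc as well. An asymptotic version of this argument shows that, unless $\nu$ is geodesic, $S$ is totally disconnected and $\nu$ vanishes on every Lipschitz curve.

*Barycenters.* Take a counterexample of least ambient dimension. By the previous step it has non-geodesic tangent measures almost everywhere, and by minimality their supports span the space. This implies that
$$
b_r(x):=\int_{B(x,r)}\nabla\|\cdot\|(z-x)\,d\nu(z)
$$
vanishes almost everywhere. On the other hand, for small $r$ the function $x\cdot b_r(x)$ has negative integral over a non-empty compact open subset of $S$.

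Barycenters built from the gradient of the norm were introduced by Del Nin and Merlo [10], who also dispose of the points of non-differentiability by lowering the ambient dimension. We use variants of both devices. Differentiating radial integrals that are constant on the support goes back to [21, 16].

### 1.3 Remarks

*The plane.* Del Nin and Merlo [10, Theorem 1.1] proved that, if a non-zero measure $\mu$ in a normed plane has a positive and finite limit $\lim_{r\to0}r^{-\alpha}\mu(B(x,r))$ almost everywhere, then $\alpha$ is an integer. Necessarily $\alpha\le2$. The measure is atomic if $\alpha=0$ and absolutely continuous if $\alpha=2$. Theorem 1.1 supplies the case $\alpha=1$, so Preiss's theorem holds in full in every normed plane.

*Higher-dimensional densities.* The reflection argument is specific to dimension one, and we make no claim about densities of dimension $2\le m<n$.

*Finite dimension is needed.* Consider the dyadic group $\Omega=\{0,1\}^{\mathbb N}$, with the coin-tossing measure and its usual distance
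$$
d(\omega,\omega')=\sum_{k\ge1}2^{-k}|\omega_k-\omega_k'|.
$$
For each $\omega$ the variable $d(\omega,\cdot)$ is uniformly distributed on $[0,1]$. Hence every ball of radius $r\le1$ has measure $r$. The map $\omega\mapsto(2^{-k}\omega_k)_k$ embeds $\Omega$ isometrically in $\ell^1$, and the image measure has density $1/2$ at every point of its support.

For $n\ge3$ define $\Phi:\Omega\to\ell_1^n$ by $\Phi(\omega)=\sum_k2^{-k}\omega_ke_{k\bmod n}$. Suppose that $\omega,\omega'$ first differ at the index $k$. The indices $k,\dots,k+n-1$ occupy distinct coordinates, and the later ones contribute at most $2^{1-n}d(\omega,\omega')$. Therefore
$$
(1-2^{2-n})\,d(\omega,\omega')\le\|\Phi(\omega)-\Phi(\omega')\|_1\le d(\omega,\omega'),
$$
and the image measure satisfies $0<\Theta^*\le(1+2^{3-n})\Theta_*<\infty$ on its support.

Neither measure charges a Lipschitz curve $\gamma$. Indeed, on the support $K$ the distance is comparable to an ultrametric. Let $t$ be a density point of $A=\gamma^{-1}(K)$. As $s\to t$ in $A$, the points $s$ and $t$ are joined by chains in $A$ with steps $o(|s-t|)$. The ultrametric inequality gives $\|\gamma(s)-\gamma(t)\|_1=o(|s-t|)$. So, for any $\eta>0$, almost all of $A$ splits into countably many Borel sets on which $\gamma$ is $\eta$-Lipschitz, and $\mathcal H^1(\gamma(A))=0$.

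Thus Theorem 1.1 fails in $\ell^1$, and $\varepsilon_n<2^{3-n}$ for $n\ge 3$, whereas Moore's Euclidean constant does not depend on $n$. Allowing all indices $k\in\mathbb Z$, with $\omega_k=0$ for $k$ sufficiently negative, gives a counterexample to Theorem 1.2 in $\ell^1$.

### 1.4 Plan of the paper

Section 2 collects facts about norms and tangent measures. Section 3 gives a rectifiability criterion in terms of approximate midpoints. The reflection argument occupies Section 4, and the barycenters are studied in Section 5. Section 6 contains the proofs of the three theorems.

## 2. Preliminaries

### 2.1 Norms

We fix a norm $N=\|\cdot\|$ on $\mathbb R^n$, with closed balls $B(x,r)$ and open balls $U(x,r)$. Distances, lengths, Lipschitz constants and $\mathcal H^1$ refer to this norm. We write $|A|$ for the Lebesgue measure of $A\subseteq\mathbb R$.

The subdifferential $\partial N(v)$ consists of the vectors $\xi$ such that $\xi\cdot v=\|v\|$ and $\xi\cdot w\le\|w\|$ for all $w$. It is non-empty, compact and convex, and it is a singleton exactly when $N$ is differentiable at $v$. Its support function is the one-sided directional derivative of $N$ at $v$. Hence $v\mapsto\partial N(v)$ is a Borel map for the Hausdorff distance. We set $\nabla N=0$ where $N$ is not differentiable, so that $\nabla N$ is bounded, Borel and odd.

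**Lemma 2.1.** *Let $\|e\|=1$, and let $\gamma:\mathbb R\to\mathbb R^n$ satisfy*
$$
\|\gamma(t)-\gamma(s)-(t-s)e\|\le\tfrac1{10}|t-s|\qquad\text{for all }s,t.\tag{2.1}
$$
*Let $\mathcal C$ be the set of vectors $v$ with $\|v-\lambda e\|\le\lambda/5$ for some $\lambda>0$. If $s<t$, then $\gamma(t)-\gamma(s)\in\mathcal C$ and*
$$
\|v+\gamma(t)-\gamma(s)\|\ge\|v\|+\tfrac12(t-s)\qquad\text{for every }v\in\mathcal C.
$$

*Proof.* The first assertion is immediate. If $\xi\in\partial N(v)$, then $\lambda\,\xi\cdot e\ge\|v\|-\lambda/5\ge3\lambda/5$. Hence $\xi\cdot(\gamma(t)-\gamma(s))\ge(\frac35-\frac1{10})(t-s)$. ∎

### 2.2 Tangent and uniform measures

Set $\mu_{x,r}(A):=r^{-1}\mu(x+rA)$. A *tangent measure* of $\mu$ at $x$ is a weak-$*$ limit of $\mu_{x,r_i}$ along some sequence $r_i\to0$. If $0<\Theta_*(\mu,x)\le\Theta^*(\mu,x)<\infty$, then every such sequence has a convergent subsequence, and $0$ belongs to the support of the limit.

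The next two lemmas are standard for Euclidean balls, see [18, Chapter 14].

**Lemma 2.2.** *Suppose that $0<\Theta_*\le\Theta^*<\infty$ holds $\mu$-almost everywhere.*

1. *Let $A$ be a Borel set. For $\mu$-almost every $x\in A$, whenever $r_i\to0$, $\mu_{x,r_i}\rightharpoonup\sigma$ and $w\in\operatorname{supp}\sigma$, there are $a_i\in A$ with $(a_i-x)/r_i\to w$.*
2. *For $\mu$-almost every $x$, every tangent measure $\sigma$ at $x$ satisfies*
$$
2t\,\Theta_*(\mu,x)\le\sigma(B(w,t))\le2t\,\Theta^*(\mu,x)\qquad\text{for all }w\in\operatorname{supp}\sigma,\ t>0.
$$

*Proof.* By the differentiation theorem, $\mu(B(x,r)\setminus A)=o(r)$ at almost every $x\in A$. For each $\delta>0$ we have $\liminf r_i^{-1}\mu(U(x+r_iw,\delta r_i))>0$. So these balls eventually meet $A$, which proves (1).

Apply (1) to the countably many closed sets
$$
A=\{x:\ 2pr\le\mu(B(x,r))\le2qr\ \text{ for all }0<r<1/j\},
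$$
with $p,q$ positive rationals and $j\in\mathbb N$. Comparing $B(w,t)$ with the balls $B((a_i-x)/r_i,t\pm\delta)$ gives $2pt\le\sigma(B(w,t))\le2qt$. Let $p\uparrow\Theta_*(\mu,x)$ and $q\downarrow\Theta^*(\mu,x)$ to obtain (2). ∎

**Lemma 2.3.** *Let $\|\cdot\|_i$ be norms, with balls $B_i$, converging locally uniformly to $\|\cdot\|$, and let $\delta_i\downarrow0$. Let $\sigma_i$ be Radon measures with $0\in\operatorname{supp}\sigma_i$ and*
$$
|\sigma_i(B_i(w,t))-2t|\le\delta_i\qquad\text{for }w\in\operatorname{supp}\sigma_i\cap B_i(0,1/\delta_i),\ 0<t\le1/\delta_i.
$$
*Then a subsequence converges to a uniform measure $\sigma$. Along it, $\operatorname{supp}\sigma$ is the set of limits of sequences $w_i\in\operatorname{supp}\sigma_i$.*

*Proof.* The masses are locally bounded, so a subsequence converges to some $\sigma$. If $w_i\in\operatorname{supp}\sigma_i$ and $w_i\to w$, comparison with the balls $B_i(w_i,t\pm\delta)$ gives $\sigma(B(w,t))=2t$ for every $t>0$. Conversely, every point of $\operatorname{supp}\sigma$ is such a limit, by lower semicontinuity on open sets. ∎

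In particular, tangent measures of a uniform measure at points of its support are uniform.

Let $\nu$ be uniform, with support $S$. For $x\in S$ and every bounded interval $J\subset[0,\infty)$ we have
$$
\nu(\{z:\ \|z-x\|\in J\})=2|J|.\tag{2.2}
$$
The usual comparison between a measure and $\mathcal H^1$ in terms of upper densities [12, 2.10.19] gives
$$
\mathcal H^1(A)\le\nu(A)\le2\mathcal H^1(A)\qquad\text{for Borel sets }A\subseteq S.\tag{2.3}
$$
Finally, $\nu$ is geodesic as soon as $S$ is isometric to $\mathbb R$, since it then assigns to each subarc its length.

## 3. Midpoints

Let $r=\|x-y\|$. We call $z$ an *approximate midpoint* of $x$ and $y$ if $\|z-x\|\le\frac23r$ and $\|z-y\|\le\frac23r$. For $r>0$ we define the lens
$$
Z(x,y):=U(x,\tfrac34r)\cap U(y,\tfrac34r).
$$
It contains $U(z,r/12)$ for every approximate midpoint $z$.

The argument of this section is a version of Besicovitch's method of circle pairs [5]. It uses the empty-lune property of minimal spanning trees [13]. Rectifiability criteria based on the tangents of general metric spaces are proved in [3, 4].

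**Lemma 3.1 (Spanning trees).** *Let $\mathcal T$ be a spanning tree of least total length on a finite set $F\subset\mathbb R^n$.*

1. *A ball of radius $\Lambda D$ contains at most $C(n,\Lambda)$ edges of $\mathcal T$ of length at least $D$.*
2. *Every point of $\mathbb R^n$ belongs to $Z(x,y)$ for at most $C(n)$ edges $xy$ of $\mathcal T$.*

*Proof.* By minimality, every edge on the path in $\mathcal T$ from $p$ to $q$ has length at most $\|p-q\|$.

Partition the ball in (1) into boundedly many sets of diameter less than $D$. If there are too many edges, two distinct ones $xy$ and $x'y'$ satisfy $\|x-x'\|<D$ and $\|y-y'\|<D$. The paths from $x$ to $x'$ and from $y$ to $y'$ do not use $xy$. So $x$ and $y$ remain connected when $xy$ is removed, which is impossible in a tree.

For (2), let $xy$ be an edge of length $r$ and let $p\in F$. One of the paths from $p$ to $x$ and from $p$ to $y$ uses $xy$, so $\max\{\|p-x\|,\|p-y\|\}\ge r$. Consequently, if $z\in Z(x,y)$, then $D:=\operatorname{dist}(z,F)$ satisfies $r/4\le D\le r$. The edge has length at least $D$ and lies in $B(z,3D)$, so (1) applies. ∎

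**Remark 3.2.** If every finite subset of a set $K$ has a spanning tree of length at most $L$, then $K$ lies on a curve of length at most $2L$. To see this, take increasing finite subsets with dense union, traverse each tree by a $2L$-Lipschitz map on $[0,1]$, and apply the Arzelà–Ascoli theorem.

**Proposition 3.3.** *Let $\mu$ be a Radon measure. Let $G$ be the set of points $x$ with $0<\Theta_*(\mu,x)\le\Theta^*(\mu,x)<\infty$ and the following property: for every tangent measure $\sigma$ at $x$ and every $w\in\operatorname{supp}\sigma$, the support of $\sigma$ contains an approximate midpoint of $0$ and $w$. Then $G$ is covered by countably many Lipschitz curves.*

*Proof.* It suffices to cover the sets
$$
G_j:=\{x\in G:\ \mu(B(x,r))\ge r/j\ \text{ for all }0<r<1/j\}.
$$
We claim that for each $x\in G_j$ there is $k\in\mathbb N$ such that
$$
\mu(Z(x,y))\ge\|x-y\|/k\qquad\text{for all }y\in G_j\text{ with }0<\|x-y\|<1/k.\tag{3.1}
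$$
Otherwise choose $y_k$ violating (3.1), and put $r_k=\|x-y_k\|$. Along a subsequence, $\mu_{x,r_k}\rightharpoonup\sigma$ and $w_k:=(y_k-x)/r_k\to w$, where $\|w\|=1$. Since $y_k\in G_j$, we have $w\in\operatorname{supp}\sigma$. Let $z\in\operatorname{supp}\sigma$ be an approximate midpoint of $0$ and $w$. For large $k$ the ball $U(z,1/24)$ lies in $Z(0,w_k)$, whose $\mu_{x,r_k}$-measure is less than $1/k$. Thus $\sigma(U(z,1/24))=0$, a contradiction.

It follows that $G_j$ is a countable union of sets $K$, each of diameter less than some $1/k$ and consisting of points that satisfy (3.1) with that $k$. By Lemma 3.1(2), a minimal spanning tree of a finite subset of $K$ has length at most
$$
k\sum_{xy}\mu(Z(x,y))\le k\,C(n)\,\mu(\{z:\operatorname{dist}(z,K)\le1\})<\infty.
$$
We conclude by Remark 3.2. ∎

## 4. Reflection argument

In this section $\nu$ is a uniform measure and $S$ is its support.

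**Lemma 4.1 (Rigidity).** *Let $z\in S$ and $0<\eta\le\infty$. Let $f:\mathbb R^n\to\mathbb R$ be $1$-Lipschitz, and suppose that*
$$
\nu\big(U(z,3\eta)\cap f^{-1}(J)\big)\le|J|\qquad\text{for every compact interval }J.
$$
*Then $f$ maps $S\cap U(z,\eta)$ isometrically onto $(f(z)-\eta,f(z)+\eta)$. If $\eta=\infty$, then $\nu$ is geodesic.*

*Proof.* Suppose that $p,q\in S\cap U(z,\eta)$ and $|f(p)-f(q)|<r<\|p-q\|$. Let $J=[f(p)-r,f(p)+r]$. The set $U(z,3\eta)\cap f^{-1}(J)$ contains $B(p,r)$ and a neighborhood of $q$ disjoint from this ball. Its measure therefore exceeds $2r=|J|$, a contradiction. Thus $f$ is isometric on $S\cap U(z,\eta)$.

The hypothesis implies $f_\#(\nu\llcorner U(z,3\eta))\le\mathcal L^1$. So for $r<\eta$ the compact set $f(S\cap B(z,r))$ has Lebesgue measure at least $2r$. It is contained in $[f(z)-r,f(z)+r]$, and hence equals this interval. ∎

### 4.1 Supports containing a continuum

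Call a point of $S$ *regular* if it has an open neighborhood in $S$ that is isometric to an open interval.

**Lemma 4.2.** *Let $I$ be an open interval, and let $\gamma:I\to S$ be injective and parametrized by arc length. If $[t-r,t+r]\subset I$, then*
$$
S\cap U(\gamma(t),r)=\gamma((t-r,t+r))\qquad\text{and}\qquad\|\gamma(t\pm r)-\gamma(t)\|=r.
$$
*In particular, every point of $\gamma(I)$ is regular.*

*Proof.* For $0<s<r$ the arc $\gamma([t-s,t+s])$ lies in $B(\gamma(t),s)$ and has measure at least $2s$, by (2.3). Its complement in $U(\gamma(t),s)$ is therefore an open null set, and is disjoint from $S$. Letting $s\uparrow r$ gives the first identity. The second follows because $\gamma$ is injective and $1$-Lipschitz. Together they show that $\gamma$ is a local isometry onto an open subset of $S$. ∎

**Proposition 4.3.** *If $S$ contains a continuum with more than one point, then $\nu$ is geodesic.*

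*Proof.* By (2.3) the continuum has finite $\mathcal H^1$ measure. Such a continuum is arcwise connected [11, Lemma 3.12], so $S$ contains a rectifiable arc. By Lemma 4.2 the set of regular points is non-empty. It is a one-dimensional manifold, locally isometric to $\mathbb R$. Choose one of its components and parametrize it by a locally isometric homeomorphism $\gamma$, defined either on a circle $\mathbb R/2L\mathbb Z$ or on an interval $(a,b)$.

*The circle is impossible.* The argument is familiar from the study of the girth of normed spaces [23]. Fix $t$. Lemma 4.2, applied on $(t-L,t+L)$ with $r\uparrow L$, gives $\|\gamma(t+L)-\gamma(t)\|=L$. Take $\xi\in\partial N(\gamma(t+L)-\gamma(t))$. The function $\xi\cdot\gamma$ is $1$-Lipschitz and increases by $L$ along both half-circles from $t$ to $t+L$. Hence
$$
\xi\cdot\gamma(s)=\xi\cdot\gamma(t)+|s-t|\qquad\text{for }|s-t|\le L.
$$
So $\gamma$ is not differentiable at $t$. This holds for every $t$, although $\gamma$ is a Lipschitz curve in $\mathbb R^n$, a contradiction.

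*The interval has no finite endpoint.* Suppose that $b<\infty$, and let $z=\lim_{t\uparrow b}\gamma(t)\in S$. Since $\gamma$ is a homeomorphism onto a component of the regular set, $z$ is not regular. Choose $\rho>0$ with $b-5\rho>a$, and set
$$
x:=\gamma(b-\rho),\qquad\Gamma:=\gamma([b-3\rho,b-\rho]),\qquad f:=\|\cdot-x\|.
$$
Lemma 4.2 with $t=b-\rho$ and $r\uparrow\rho$ gives $f(z)=\rho$. With $t=b-\rho-r$ it gives $f(\gamma(b-\rho-r))=r$ for $0\le r\le2\rho$. By (2.3), $\nu(\Gamma\cap f^{-1}(J))\ge|J|$ for every interval $J\subseteq[0,2\rho]$. So (2.2) yields
$$
\nu(f^{-1}(J)\setminus\Gamma)\le|J|.
$$
For small $\eta$, the ball $U(z,3\eta)$ is disjoint from $\Gamma$ and is mapped by $f$ into $[0,2\rho]$. Lemma 4.1 then shows that $z$ is regular, a contradiction. The endpoint $a$ is treated in the same way.

Thus $\gamma$ is defined on $\mathbb R$, and Lemma 4.2 applies for all $t$ and $r$. It shows that $\gamma$ is an isometry onto $S$. ∎

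### 4.2 Measures charging a curve

**Proposition 4.4.** *Suppose that $\nu$ is not geodesic. Then:*

1. *every point of $S$ has arbitrarily small neighborhoods in $S$ that are compact and open in $S$;*
2. *$\nu$ vanishes on every Lipschitz curve.*

*Proof.* By Proposition 4.3, the compact sets $S\cap B(x,1)$ are totally disconnected. They therefore have a basis of closed and open sets, which gives (1). We prove (2) by contradiction.

*Step 1: choice of a curve.* If $\nu$ charges a Lipschitz curve, then by (2.3) the set $S$ meets it in positive length. Hence $S$ meets some regular $C^1$ arc in positive length. Restricting to a short subarc and extending it affinely, we find $\gamma:\mathbb R\to\mathbb R^n$ satisfying (2.1) such that $A:=\gamma^{-1}(S)$ has positive measure. By the theorems of Lebesgue and Egorov, there is a compact set $A'\subseteq A$ of positive measure with
$$
\lim_{r\to0}\ \sup_{t\in A'}\frac{|[t-r,t+r]\setminus A|}{r}=0.\tag{4.1}
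$$
After translations, $0\in A'$ is a density point of $A'$ and $\gamma(0)=0$. Fix $\rho>0$ such that
$$
|[0,5\rho]\setminus A'|<\rho/4.\tag{4.2}
$$

*Step 2: reflecting a point onto $\gamma(A')$.* We claim that for every $z\in B(0,\rho/10)$ there are $u,t\in A'$ with
$$
u\ge\rho,\qquad t-u\ge\tfrac23\rho,\qquad\|\gamma(t)-\gamma(u)\|=\|z-\gamma(u)\|.\tag{4.3}
$$

For $u\in[\rho,2\rho]$ we have $\|\gamma(u)-z-ue\|\le u/5$. Hence $D(u):=\|\gamma(u)-z\|$ lies in $[\frac45\rho,\frac{12}5\rho]$, and it is increasing in $u$ by Lemma 2.1. Choose $T(u)>u$ with $\|\gamma(T(u))-\gamma(u)\|=D(u)$. By (2.1),
$$
u+\tfrac23\rho\le T(u)\le5\rho.
$$

Let $\rho\le u<u'\le2\rho$. If $T(u)\le u'$, then $T(u')-T(u)\ge\frac23\rho\ge\frac23(u'-u)$. If $T(u)>u'$, apply Lemma 2.1 to $v=\gamma(T(u))-\gamma(u')$ to get
$$
\|v\|+\tfrac12(u'-u)\le D(u)\le D(u')\le\|v\|+\tfrac{11}{10}|T(u')-T(u)|.
$$
In both cases $|T(u')-T(u)|\ge(u'-u)/3$, so $T$ has a $3$-Lipschitz inverse on its image. By (4.2), the set of $u\in[\rho,2\rho]$ with $u\notin A'$ or $T(u)\notin A'$ has outer measure less than $\rho/4+3\rho/4$. Any other $u$, with $t=T(u)$, satisfies (4.3).

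*Step 3: blowing up at a gap.* By (1), choose neighborhoods $P_i\subset U(0,1/i)$ of $0$ in $S$ that are compact and open in $S$. Choose $z_i\in P_i$ and $q_i\in S\setminus P_i$ with
$$
r_i:=\|z_i-q_i\|=\operatorname{dist}(P_i,S\setminus P_i)>0.
$$
By (2.2) we have $r_i\le2/i$. Every point of $S$ lies in $P_i$ or in $S\setminus P_i$, so
$$
S\cap U(z_i,r_i)\cap U(q_i,r_i)=\emptyset.\tag{4.4}
$$

For large $i$, let $u_i,t_i$ be given by Step 2 with $z=z_i$. The points $x_i:=\gamma(u_i)$ and $y_i:=\gamma(t_i)$ belong to $S$, and
$$
D_i:=\|z_i-x_i\|=\|y_i-x_i\|,\qquad\|y_i-z_i\|\ge\tfrac45\rho.
$$
Define
$$
f_i(w):=\frac{\|z_i+r_iw-x_i\|-D_i}{r_i},\qquad g_i(w):=\frac{\|y_i+r_iw-x_i\|-D_i}{r_i},\qquad\gamma_i(s):=\frac{\gamma(t_i+r_is)-y_i}{r_i}.
$$
These maps vanish at the origin. The first two are $1$-Lipschitz and the third is $\frac{11}{10}$-Lipschitz. Along a subsequence they converge locally uniformly to $f$, $g$ and $\gamma_\infty$. By Lemma 2.3 we may also assume that $\nu_{z_i,r_i}\rightharpoonup\sigma$ and $\nu_{y_i,r_i}\rightharpoonup\tau$, where $\sigma$ and $\tau$ are uniform, and that $(q_i-z_i)/r_i\to q\in\operatorname{supp}\sigma$, where $\|q\|=1$.

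Let $J$ be a compact interval and $J_\delta$ its open $\delta$-neighborhood. For fixed $R$ and large $i$, the balls $U(z_i,Rr_i)$ and $U(y_i,Rr_i)$ are disjoint. Thus (2.2), with center $x_i$, gives
$$
\nu_{z_i,r_i}\big(U(0,R)\cap f_i^{-1}(J_{2\delta})\big)+\nu_{y_i,r_i}\big(U(0,R)\cap g_i^{-1}(J_{2\delta})\big)\le2|J_{2\delta}|.
$$
The two sets eventually contain the open sets $U(0,R)\cap f^{-1}(J_\delta)$ and $U(0,R)\cap g^{-1}(J_\delta)$. Letting $i\to\infty$, then $\delta\to0$ and $R\to\infty$, we obtain
$$
\sigma(f^{-1}(J))+\tau(g^{-1}(J))\le2|J|.\tag{4.5}
$$

By (4.1), for each $s\in\mathbb R$ there are $s_i\to s$ with $t_i+r_is_i\in A$. Hence $\gamma_\infty(\mathbb R)\subseteq\operatorname{supp}\tau$. For fixed $s<s'$ and large $i$ we have $t_i+r_is>u_i$, by (4.3). Lemma 2.1 with $v=\gamma(t_i+r_is)-x_i$ then gives, in the limit,
$$
g(\gamma_\infty(s'))-g(\gamma_\infty(s))\ge\tfrac12(s'-s).
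$$
It follows that $g(\operatorname{supp}\tau)=\mathbb R$. So $g^{-1}(J)$ contains a ball of radius $|J|/2$ centered on $\operatorname{supp}\tau$, and $\tau(g^{-1}(J))\ge|J|$.

By (4.5), $\sigma(f^{-1}(J))\le|J|$ for every $J$. Lemma 4.1 shows that $\sigma$ is geodesic. Its support therefore contains a point at distance $1/2$ from both $0$ and $q$. By the convergence of supports in Lemma 2.3, this contradicts (4.4) for large $i$. ∎

## 5. Barycenters

Call a uniform measure $\nu$ *spanning* if at $\nu$-almost every point it has a tangent measure whose support spans $\mathbb R^n$. In this section $\nu$ is a spanning uniform measure, with support $S$.

The first lemma uses the fact that a singular set of a convex function is, along suitable pieces, tangent to proper subspaces; compare [1].

**Lemma 5.1 (Differentiability).** *For every $x\in\mathbb R^n$, the norm is differentiable at $z-x$ for $\nu$-almost every $z$.*

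*Proof.* Otherwise, by Lusin's theorem, there is a compact set $A$ with $\nu(A)>0$ on which $z\mapsto\partial N(z-x)$ is continuous and never a singleton. Choose $z\in A$ satisfying Lemma 2.2(1) and having a tangent measure $\sigma=\lim\nu_{z,r_i}$ with spanning support.

Let $w\in\operatorname{supp}\sigma$, and take $a_i\in A$ with $(a_i-z)/r_i\to w$. Given $\xi\in\partial N(z-x)$, continuity provides $\xi_i\in\partial N(a_i-x)$ with $\xi_i\to\xi$. By convexity,
$$
\xi\cdot(a_i-z)\le\|a_i-x\|-\|z-x\|\le\xi_i\cdot(a_i-z).
$$
The middle term, divided by $r_i$, therefore converges to $\xi\cdot w$. So $\xi\cdot w$ does not depend on the choice of $\xi$. Since the vectors $w$ span $\mathbb R^n$, the set $\partial N(z-x)$ is a singleton, a contradiction. ∎

**Proposition 5.2 (Vanishing barycenters).** *For $\nu$-almost every $x$ and every $r>0$,*
$$
b_r(x)=\int_{B(x,r)}\nabla N(z-x)\,d\nu(z)=0.
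$$

*Proof.* The function
$$
F(y):=\int(r-\|z-y\|)_+\,d\nu(z)=\int_0^r\nu(B(y,t))\,dt
$$
equals $r^2$ on $S$. Let $x\in S$ have a tangent measure $\sigma=\lim\nu_{x,r_i}$ with spanning support. Given $w\in\operatorname{supp}\sigma$, choose $a_i\in S$ with $(a_i-x)/r_i\to w$.

The quotients
$$
\frac{(r-\|z-a_i\|)_+-(r-\|z-x\|)_+}{r_i}
$$
are uniformly bounded, and for large $i$ they vanish outside $B(x,2r)$. The sphere $\partial B(x,r)$ is $\nu$-null by (2.2). Together with Lemma 5.1, this shows that the quotients converge $\nu$-almost everywhere to $\mathbf 1_{B(x,r)}(z)\,\nabla N(z-x)\cdot w$. By dominated convergence,
$$
b_r(x)\cdot w=\lim_{i\to\infty}\frac{F(a_i)-F(x)}{r_i}=0.
$$
The vectors $w$ span $\mathbb R^n$, so $b_r(x)=0$. ∎

**Corollary 5.3.** *No non-empty compact subset of $S$ is open in $S$.*

*Proof.* Let $P$ be such a set, and take $0<r<\operatorname{dist}(P,S\setminus P)$. Set $\Delta:=\{(x,z)\in P\times P:\|z-x\|\le r\}$. For $x\in P$ we have $S\cap B(x,r)\subseteq P$, so Proposition 5.2 gives
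$$
0=\int_Px\cdot b_r(x)\,d\nu(x)=\iint_\Delta x\cdot\nabla N(z-x)\,d\nu(z)\,d\nu(x).
$$
Exchange $x$ and $z$, and use that $\nabla N$ is odd. By Lemma 5.1 and (2.2), the last integral equals
$$
-\frac12\iint_\Delta(z-x)\cdot\nabla N(z-x)\,d\nu(z)\,d\nu(x)=-\frac12\iint_\Delta\|z-x\|\,d\nu(z)\,d\nu(x)=-\frac{r^2}2\,\nu(P).
$$
This is negative, since $P$ is a non-empty open subset of the support. ∎

## 6. Proofs of the main theorems

### 6.1 Proof of Theorem 1.2

Geodesic measures are clearly uniform. We prove the converse by contradiction.

(i) **Setup.** Let $n$ be the least dimension of a normed space carrying a uniform measure $\nu$ that is not geodesic.

(ii) **Non-geodesic tangents.** Let $G$ be the set of points of $\operatorname{supp}\nu$ at which every tangent measure is geodesic. A geodesic line contains a midpoint of any two of its points. So, by Proposition 3.3, $G$ is covered by countably many Lipschitz curves. By Proposition 4.4(2), $\nu(G)=0$.

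(iii) **The measure is spanning.** At each point of $\operatorname{supp}\nu\setminus G$ there is a tangent measure that is uniform and not geodesic. It has the same properties as a measure on the linear span of its support, with the restricted norm. By the minimality of $n$, this span is $\mathbb R^n$.

(iv) **Conclusion.** By Corollary 5.3, $\operatorname{supp}\nu$ has no non-empty compact open subset. This contradicts Proposition 4.4(1). ∎

### 6.2 Proof of Theorem 1.1

(i) **Almost uniform measures have midpoints.** We claim that there is $\delta=\delta(n)\in(0,1)$ with the following property, for every norm on $\mathbb R^n$. Let $\sigma$ be a Radon measure, let $x,y\in\operatorname{supp}\sigma$ and $r=\|x-y\|>0$, and suppose that
$$
|\sigma(B(w,t))-2t|\le\delta r\qquad\text{for }w\in\operatorname{supp}\sigma\cap B(x,r/\delta),\ 0<t\le r/\delta.\tag{6.1}
$$
Then $\operatorname{supp}\sigma$ contains an approximate midpoint of $x$ and $y$.

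Otherwise there are counterexamples $\|\cdot\|_i,\sigma_i,x_i,y_i$ with $\delta_i\downarrow0$. After translating and rescaling, $x_i=0$ and $\|y_i\|_i=1$. By John's theorem, after linear changes of variables each norm lies between the Euclidean norm and $\sqrt n$ times it. Along a subsequence the norms converge to a norm, $y_i\to y$, and $\sigma_i$ converges to a uniform measure as in Lemma 2.3. The limit is geodesic by Theorem 1.2, so its support contains a point at distance $1/2$ from both $0$ and $y$. Nearby points of $\operatorname{supp}\sigma_i$ are approximate midpoints of $0$ and $y_i$ for large $i$. This proves the claim.

We set $\varepsilon_n:=\delta^2/4$.

(ii) **Tangent measures.** Let $\mu$ be as in Theorem 1.1. By Lemma 2.2(2), at almost every $x$, every tangent measure divided by $\Theta_*(\mu,x)$ is a measure $\sigma$ with
$$
|\sigma(B(w,t))-2t|\le2\varepsilon_nt\qquad\text{for all }w\in\operatorname{supp}\sigma,\ t>0.
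$$
This implies (6.1) for every pair of distinct points in its support.

(iii) **Conclusion.** By (i), (ii) and Proposition 3.3, $\mu$ is concentrated on countably many Lipschitz curves. Since $\Theta^*<\infty$ almost everywhere, we also have $\mu\ll\mathcal H^1$. ∎

### 6.3 Proof of Theorem 1.3

Let $\delta$ be as above and $\mu=\mathcal H^1\llcorner E$. Constants depend only on $n,C_0,C_1$. Fix $x_0\in E$ and $R>0$; we may assume that $R\le\operatorname{diam}E$. By Remark 3.2, it suffices to bound by $CR$ the length of a minimal spanning tree of a finite subset of $E\cap B(x_0,R)$. We divide its edges $xy$, of length $r$, into three classes.

(i) **Edges with an approximate midpoint in $E$.** For these, $\mu(Z(x,y))\ge cr$. By Lemma 3.1(2), their total length is at most $C\mu(B(x_0,3R))\le CR$.

(ii) **Edges with $r\ge\delta R/4$.** By Lemma 3.1(1) there are at most $C$ of them, and each has length at most $2R$.

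(iii) **The remaining edges.** To each we associate the box
$$
Q_{xy}:=(E\cap B(x,r))\times[2r/\delta,4r/\delta]\subseteq(E\cap B(x_0,2R))\times(0,R).
$$
Suppose that some $(x',t)\in Q_{xy}$ is good. Since $B(x,r/\delta)\subseteq B(x',t)$ and $\varepsilon_nt\le\delta r$, the corresponding measure satisfies (6.1). Then $E$ contains an approximate midpoint of $x$ and $y$, which is excluded in this class. Hence $Q_{xy}\subseteq\mathcal B$.

Each box has measure at least $cr$ for $d\mu\,dt/t$. If $(x',t)\in Q_{xy}$, then the edge $xy$ has length at least $\delta t/4$ and lies in $B(x',\delta t)$. So the boxes have bounded overlap by Lemma 3.1(1). The hypothesis on $\mathcal B$ now bounds the total length of these edges by $CR$. ∎
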